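\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mainthm}{Theorems \ref{thm:above}, \ref{thm:lower}, \ref{thm:poly} and \ref{thm:exp}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Dv}{\mathrm{Div}}
\newcommand{\Fill}{\mathrm{Fill}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\str}{\mathrm{str}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title{Polynomial and exponential divergence in mapping class groups}
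\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of the $k$--dimensional divergence of the mapping class group of a surface of genus $g$: for every $k$ when $g\le 1$, and for all but at most $g-1$ values of $k$ otherwise. It is $x^{k+2}$ when $k$ is less than the homotopy dimension of the curve complex, exponential or infinite when $k$ is one less than the rank, and $x^k$ from the rank on. In particular, the $1$--dimensional divergence is cubic whenever the rank is at least three. We also prove the linear isoperimetric inequality at and above the rank.
\end{abstract}

\maketitle

\section{Introduction}

Higher dimensional divergence measures the cost of filling near infinity. One takes a $k$--cycle of volume at most $Ar^k$ outside a ball of radius $r$, and asks for the least volume of a filling outside the concentric ball of radius $\delta r$. The worst case is $\Dv_k(r)$. These functions were introduced by Brady and Farb \cite{BF}, and in non-positive curvature they detect the rank \cite{Wen06}. In a symmetric space of non-compact type, for instance, $\Dv_k$ is exponential when $k$ is one less than the rank \cite{BF,Leu}.

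Let $S$ be a connected oriented surface of genus $g$ with $p$ punctures. The rank of its mapping class group $\MCG(S)$ is the complexity $\xi=3g+p-3$. Behrstock and Dru\c{t}u \cite{BD} proved that $\Dv_k\succeq x^{k+2}$ for $k<\xi$, and that $\Dv_k=o(x^{k+1})$ for $k\ge\xi$. They improved the second estimate to $\Dv_k\asymp x^k$ in genus $0$ and $1$ and for the closed surface of genus $2$. They asked for the exact order of $\Dv_1$, and conjectured a linear isoperimetric inequality in all dimensions $k\ge\xi$. The $0$--divergence is quadratic \cite{Beh}. To our knowledge, the only other upper bound below the rank is $\Dv_1\preceq x^4$ for $g\ge5$. It is due to Abrams, Brady, Dani, Duchin and Young \cite{ABDDY2}, who suggested that the true order is cubic.

Our answer involves a second number. By Harer \cite{Har}, the curve complex $\CC(S)$ is homotopy equivalent to a wedge of spheres of dimension
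\[
\omega=\begin{cases} p-4 & \text{if } g=0,\\ 2g-2 & \text{if } p=0,\\ 2g+p-3 & \text{otherwise.}\end{cases}
\]
One has $\omega\le\xi-1$, with equality exactly for the low genus surfaces listed above.

\begin{mainthm}
Let $\xi\ge2$ and $k\ge1$, and let $\Dv_k$ be the $k$--dimensional divergence of $\MCG(S)$.
\begin{enumerate}
\item If $k<\omega$ then $\Dv_k\asymp x^{k+2}$.
\item If $\omega\le k\le\xi-2$ then $x^{k+2}\preceq\Dv_k\preceq e^x$.
\item If $k=\xi-1$ then $\Dv_k\asymp e^x$ when $\omega<\xi-1$, and $\Dv_k$ is infinite when $\omega=\xi-1$.
\item If $k\ge\xi$ then $\Dv_k\asymp x^k$.
\end{enumerate}
\end{mainthm}

The lower bound $x^{k+2}$ is that of \cite{BD}. By (1) it is sharp in low dimensions, and by (3) it is far from sharp just below the rank. The case $k=1$ answers the question of Behrstock and Dru\c{t}u: \emph{the $1$--dimensional divergence is cubic if $\xi\ge3$, and infinite if $\xi=2$.} Their conjecture is proved in Theorem \ref{thm:linear}.

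The range in (2) is empty when $\omega=\xi-1$, so for those surfaces every divergence function is now known. Otherwise it contains $g-2$ values of $k$ if $S$ is closed and $g-1$ values if not. We do not determine the order in that range.

We fill cycles by chains, as in \cite{ABDDY1,Wen06}. Statements (1)--(3) are also proved for spheres filled by balls, which is the setting of \cite{BD}, and so is the isoperimetric inequality. The latter gives (4) in the conventions of \cite{BD} by \cite[Proposition 2.7]{BD}. Unlike \cite{BD}, we do not discard spheres that have no filling outside the ball. For $k<\xi$ this matters only in the second half of (3).

\medskip

The main work is the upper bound in (1). The idea of pushing a filling out of the ball by large Dehn twists comes from \cite{ABDDY2}, following \cite{ABDDY1}. Done cell by cell, it may stretch every direction by a factor $r$. We first replace the cycle by boundedly many boxes, each a product of paths in disjoint subsurfaces. This uses Bowditch's coarse median theorem \cite{Bow}, and is akin to the cubulation of hulls in \cite{BHS}. We then choose twisting curves that vary in only one direction of each box, so that a single factor $r$ is lost.

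The linear isoperimetric inequality adapts an argument of Peteranderl \cite{Pet}, who recently proved it for $CAT(0)$--spaces of finite asymptotic Nagata dimension. The absorption step is his, and we supply a combinatorial approximation lemma that needs only a combing. This inequality yields the exponential lower bound. The exponential upper bound is a quantitative form of Harer's duality.

\medskip

Section \ref{sec:prelim} fixes terminology and collects the results we use. Section \ref{sec:iso} treats the dimensions $k\ge\xi$, and Section \ref{sec:lower} contains the lower bounds. The polynomial and exponential upper bounds are proved in Sections \ref{sec:poly} and \ref{sec:exp}.

\section{Preliminaries}\label{sec:prelim}

\subsection{General terminology}

Throughout, $\xi\ge2$, $k\ge1$, and $G$ is the finite index subgroup of $\MCG(S)$ that fixes every puncture. The letter $C$ denotes constants that depend only on $S$ and $k$. The letters $K,K'$ denote constants that may depend on further parameters, but never on a radius or a centre. All may change from line to line. In dimension $k$ we write $f\preceq f'$ if $f(x)\le Kf'(Kx+K)+Kx^k+K$ for large $x$, and $f\asymp f'$ if both inequalities hold.

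Our model for $G$ is the thick part $X$ of Teichm\"uller space, where all closed geodesics have length at least a small $\varepsilon_0$. It is a contractible $2\xi$--manifold with corners, on which $G$ acts properly and cocompactly. For a multicurve $\sigma$, the face $X_\sigma$ on which the curves of $\sigma$ have length $\varepsilon_0$ is contractible, and its stabilizer acts on it cocompactly. See \cite[Proposition 2.1]{IJ} and \cite{JW}. We put $X_\emptyset=X$. We fix an invariant triangulation in which the faces are subcomplexes, and measure distances in its $1$--skeleton.

Two standard tools are used without comment. First, consider a simplicial or cube complex of bounded dimension, or a product of such. A map from its vertices to $X$ that is bounded on each cell extends to a cellular map that is uniformly Lipschitz on cells. This also holds relative to a subcomplex. Second, Lipschitz chains and discs can be made simplicial, moving them a bounded distance and multiplying their volume by a bounded factor \cite[Chapter 10]{ECHLPT}.

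The group $G$ is automatic \cite{Mos}. Extending the combing gives, for each vertex $y$, a cellular $C$--Lipschitz map $q_y\colon X\times[0,\infty)\to X$ with $q_y(x,0)=y$, and $q_y(x,t)=x$ for $t\ge C\dist(x,y)+C$. It induces a \emph{cone operator} $c_y$ on augmented chains, with $c_y(1)=y$ and $\partial c_y+c_y\partial=\id$. If $z$ lies in $B(y,s)$, $s\ge1$, then $c_yz$ lies in $B(y,Cs)$ and has mass at most $Cs$ times that of $z$.

\subsection{Higher dimensional filling functions}

Chains have integer coefficients. The \emph{mass} $\M(Z)$ is the sum of their absolute values, and $\Fill(Z)$ is the least mass of a chain with boundary $Z$. \emph{Spheres} and \emph{balls} are simplicial maps from triangulated spheres and balls, and their \emph{volume} is the number of non-collapsed top simplices.

Given a vertex $o$, the \emph{centre}, put $|x|=\dist(o,x)$, and let $\Omega_r$ be the subcomplex spanned by the vertices with $|x|\ge r$. Then $\Dv_k(r)$ is the supremum, over all centres and all $k$--cycles $Z$ in $\Omega_r$ with $\M(Z)\le Ar^k$, of the least mass of a filling of $Z$ in $\Omega_{\delta r}$. If there is no such filling the value is $\infty$. With spheres and balls in place of cycles and chains, we speak of \emph{spherical divergence}. Our upper bounds hold for all $A$ and all $\delta\le\delta_0(S,k)$. Our lower bounds hold for all $\delta$ and all $A\ge A_0(S,k)$.

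The next lemma is the usual Hurewicz argument of Gromov and White.

\begin{lem}\label{lem:hur}
Let $k\ge2$, and let $\Omega\subset\Omega'$ be subcomplexes of $X$ such that $\Omega^{(k-1)}\to\Omega'$ is null-homotopic. If the cycle of a $k$--sphere in $\Omega$ bounds a chain $D$ in $\Omega$, then the sphere bounds a ball in $\Omega'$ of volume at most $\M(D)$.
\end{lem}

\proof The inclusion of $\Omega^{(k)}$ in the $k$--skeleton of $\Omega'$ extends to $\Omega^{(k)}\cup\mathrm{Cone}(\Omega^{(k-1)})$. This complex is $(k-1)$--connected and $k$--dimensional. By the Hurewicz theorem, the sphere is homotopic in it to the sum of the boundaries of the $\M(D)$ simplices of $D$. The homotopy maps to the $k$--skeleton of $\Omega'$, so it has no volume. \endproof

\subsection{Subsurfaces and twists}

A \emph{domain} is a connected essential subsurface other than a pair of pants, up to isotopy. Annuli and $S$ are allowed, and the boundary of an annulus means its core. Two distinct domains are \emph{nested}, \emph{disjoint}, or \emph{overlap}; an annulus around a boundary curve of $W$ counts as disjoint from $W$. A curve \emph{cuts} $U$ if it has non-empty projection to the curve graph of $U$. For $x\in X$, let $\pi_U(x)$ be the projection of a shortest marking at $x$, and let $d_U$ be the distance between projections. A curve is \emph{$K$--short} at $x$ if its hyperbolic length is at most $K$. The \emph{pieces} of a multicurve are the annuli around its curves and the complementary components other than pairs of pants.

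We use the following facts.
\begin{enumerate}
\item[(P1)] The curve graphs of domains are uniformly hyperbolic, and the $\pi_U$ are uniformly coarsely Lipschitz. If $d_U(x,y)\le K$ for all $U$, then $\dist(x,y)\le K'$ \cite{MM1,MM2}.
\item[(P2)] If $U,V$ overlap then $\min\{d_U(x,\partial V),d_V(x,\partial U)\}\le C$ \cite{Beh}. If $U\subsetneq V$ and $d_U(x,y)>C$, then $\pi_V(\partial U)$ is within $C$ of a geodesic from $\pi_V(x)$ to $\pi_V(y)$ \cite{MM2}.
\item[(P3)] The following are equivalent, with bounds depending only on each other: $\sigma$ is short at $x$; $x$ is close to $X_\sigma$; $d_V(x,\sigma)$ is bounded over all $V$ cut by $\sigma$. The face $X_\sigma$ is a coarse Lipschitz retract of $X$. Projection makes it quasi-isometric to the product of the marking complexes of the pieces of $\sigma$. The classes supported in a given set of pieces generate an undistorted subgroup. See \cite{MM2}, \cite[\S3]{BKMM}, \cite[\S2.4]{BD}.
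\item[(P4)] There is a coarsely Lipschitz map $\mu\colon X^3\to X$ such that $\pi_U\mu(x,y,z)$ is within $C$ of a centre of the projected triangle, for all $U$ \cite{BM11}. For every set $F$ of at most $m$ vertices there are a finite median algebra $\Pi$ and maps $F\to\Pi$ and $\lambda\colon\Pi\to X$ with the following properties: their composition moves points at most $K$, the map $\lambda$ respects medians up to error $K$, and $\#\Pi\le K$. Here $K=K(m)$ \cite{Bow}.
\end{enumerate}

Let $\OO$ be the space of multicurves with real weights $\bt=(t_\gamma)$. It is a union of Euclidean spaces, and we give it the standard cubulation and the $\ell^1$ norm $\|\bt\|$. For integer weights, $T^\bt$ is the corresponding multitwist. Given a centre $o$, let $\tau_\gamma(x)$ be the signed twisting of $x$ relative to $o$ in the annulus around $\gamma$. We need four properties; see \cite[\S2.4]{MM2} and \cite{FLM}.
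\begin{enumerate}
\item[(T1)] $|\tau_\gamma(o)|\le C$ and $|\tau_\gamma(x)-\tau_\gamma(y)|\le C\dist(x,y)+C$.
\item[(T2)] If $\bt$ is supported on a multicurve containing $\gamma$, then $|\tau_\gamma(T^\bt x)-\tau_\gamma(x)-t_\gamma|\le C$.
\item[(T3)] If $\gamma$ and a curve crossing it are $K$--short at both $x$ and $y$, then $|\tau_\gamma(x)-\tau_\gamma(y)|\le K'$.
\item[(T4)] If the support of $\bt$ is $K$--short at $x$, then $\dist(x,T^\bt x)\le C\|\bt\|+K'$.
\end{enumerate}
In (T4) the constant $C$ is independent of $K$. Indeed, $x$ is close to the corresponding face, on which each twist has displacement at most $C$.

\subsection{Signed curves}

Let $L$ be the unit sphere of $\OO$. It is the simplicial complex whose vertices are the \emph{signed curves} $\pm\gamma$, and whose simplices are the multicurves with a sign on each component.

\begin{lem}\label{lem:signed}
Let $W_1,\dots,W_j$, $j\ge0$, be disjoint domains, each an annulus or of complexity one. For every curve that cuts no $W_i$ choose one or both signs, and let $L'\subset L$ be the subcomplex spanned by these signed curves. Then $L'$ is $(\omega-j-1)$--connected.

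Moreover, suppose that the $\partial W_i$ are $K$--short at a vertex $x$. Consider a simplicial map to $L'$ from a complex of dimension at most $\omega-j-1$ with at most $K$ simplices, using only $K$--short curves. It extends to a triangulation of the cone with at most $K'$ simplices, using only $K'$--short curves. Here $K'$ depends only on $K$ and $S$.
\end{lem}

\proof Let $\sigma$ consist of $m\ge1$ curves, and suppose $S\setminus\sigma$ has $a$ planar components. By Harer's theorem, the link of $\sigma$ is a wedge of spheres of dimension $-\chi(S)-a-1$. The dual graph of $\sigma$ shows that $a\le m+1$, that $a\le m$ if $g\ge1$, and that $a\le m-1$ if $S$ is closed. In every case the dimension is at least $\omega-m$. So $\CC(S)$ is weakly Cohen--Macaulay of dimension $\omega$, and the link of $\sigma$ is weakly Cohen--Macaulay of dimension $\omega-m$. Replacing each vertex by one or two copies preserves this property \cite[Proposition 3.5]{HW}.

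Let $\Delta=\bigcup\partial W_i$, and let $\beta$ consist of one curve inside each $W_i$ of complexity one. The curves that cut no $W_i$ span the join of the simplex $\Delta$ with the link of $\Delta\cup\beta$. Hence $L'$ is the join of $\#\Delta$ non-empty sets with an $(\omega-\#\Delta-\#\beta-1)$--connected complex. It is therefore $(\omega-\#\beta-1)$--connected, and $\#\beta\le j$.

Up to the action of $G$, there are finitely many possibilities for $x$, the $W_i$ and the given map. The choices of signs form a compact space in the product topology. An extension involves finitely many curves, so it works for an open set of choices. This gives the uniform bound. \endproof

\section{Isoperimetry and divergence from the rank on}\label{sec:iso}

\subsection{Isoperimetry}

\begin{thm}\label{thm:linear}
If $k\ge\xi$, then $\Fill(Z)\le C\M(Z)$ for every $k$--cycle $Z$ in $X$, and every $k$--sphere of volume $v$ bounds a ball of volume at most $Cv$.
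\end{thm}

The proof rests on a discrete version of approximation by nerves; compare \cite{BWY,Pet}. Random thresholds take the place of the Federer--Fleming projection.

\begin{lem}\label{lem:approx}
For every $s\ge1$ there are a simplicial complex $\Sigma$, a \emph{base point} in $X$ for each of its vertices, a chain map $\str\colon C_*(\Sigma)\to C_*(X)$, a random simplicial map $\rho\colon X\to\Sigma$, and a random chain homotopy $H$ with $\id-\str\,\rho_*=\partial H+H\partial$, such that:
\begin{enumerate}
\item for a $j$--simplex $\Delta$ of $\Sigma$, its base points and $\str\,\Delta$ lie in a ball of radius $Cs$, and $\M(\str\,\Delta)\le Cs^j$;
\item for a $j$--simplex $e$ of $X$, the chain $He$ and the base points of $\rho(e)$ lie within $Cs$ of $e$, and $\E\,\M(\rho_*e)\le Cs^{-j}$, $\E\,\M(He)\le Cs$.
\end{enumerate}
\end{lem}

\proof The group $G$ has finite Assouad--Nagata dimension \cite{Hume}. So the vertices of $X$ are covered by families $\UU_0,\dots,\UU_N$, $N\le C$, of sets of diameter at most $Cs$, where two sets of the same family are more than $3s$ apart. We call the index of a set its colour. The vertices of $\Sigma$ are these sets, and they span a simplex if their pairwise distances are at most $3s$. Choose a base point $y_U\in U$ for each.

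Choose independent uniform thresholds $t_0,\dots,t_N\in[0,s]$. Let $\rho(x)$ be the set $U\in\UU_i$ with $\dist(x,U)\le t_i$, for the least $i$ for which there is one. This map is simplicial. Suppose the vertices of a simplex $e$ have $l$ distinct images. These have $l$ distinct colours. For each such colour $i$ except the largest, $t_i$ lies between the least and the greatest value of $\dist(\cdot,\bigcup\UU_i)$ on $e$, which differ by at most $1$. So this event has probability at most $Cs^{1-l}$.

Define a chain map $\Theta$ from the join $\Sigma*X$ to $X$ by
\[
\Theta[U_1,\dots,U_l;e]=c_{y_{U_1}}\cdots c_{y_{U_l}}e,
\]
where the colours increase and $e$ may be empty. It is the identity on $C_*(X)$. Let $\str$ be its restriction to $\Sigma$; then (1) holds. Let $H$ be the composition of $\Theta$ with the prism operator between $\rho$ and the inclusion of $X$ in $\Sigma*X$. If $e$ has $l$ images, each term of $He$ involves at most $l$ cone operators, so $\M(He)\le Cs^l$. Now (2) follows from the probability estimate. \endproof

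For a $k$--cycle $Z$ and $s=C\M(Z)^{1/k}$, we have $\rho_*Z=0$ with probability at least $1/2$. This recovers the Euclidean inequality
\begin{equation}\label{eq:eucl}
\Fill(Z)\le C\M(Z)^{1+1/k}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
For $k\ge\xi$, every $k$--cycle of mass at most $Cs^k$ has a filling of mass at most $\epsilon(s)s^{k+1}$, where $\epsilon(s)\to0$. This is Wenger's theorem \cite[Theorem 1.2]{Wen11}, which applies because $X$ has cone-type inequalities and asymptotic rank $\xi$ \cite{BM08}; see \cite[Theorem 3.1]{BD}.

We now argue as in \cite{Pet}. Let $W$ be a least mass filling of $Z$. Then $Z=\partial HZ+\partial\,\str\,\rho_*W$. For each $(k+1)$--simplex $\Delta$ of $\rho_*W$, the cycle $\partial\,\str\,\Delta$ has mass at most $Cs^k$. Filling these cycles separately and taking expectations,
\[
\M(W)\le\E\bigl(\M(HZ)+\epsilon(s)s^{k+1}\M(\rho_*W)\bigr)\le Cs\,\M(Z)+C\epsilon(s)\M(W).
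\]
Fix $s$ with $C\epsilon(s)\le1/2$. The statement for spheres follows from Lemma \ref{lem:hur} with $\Omega=\Omega'=X$.
\end{proof}

\subsection{Divergence}

For a chain $W$ and an integer $t$, let $W_t$ be the part of $W$ on simplices all of whose vertices have $|x|\le t$. Put $v(t)=\M(W_t)$. Then
\begin{equation}\label{eq:slice}
\partial W_t=(\partial W)_t-E_t,\qquad \M(E_t)\le C\bigl(v(t+1)-v(t)\bigr),
\end{equation}
since $E_t$ consists of faces of simplices of $W_{t+1}-W_t$. If $W$ has least mass for its boundary, so does $W_t$. If moreover $\dim W>\xi$, Theorem \ref{thm:linear} gives
\begin{equation}\label{eq:growth}
v(t)\le C\M\bigl((\partial W)_t\bigr)+C\bigl(v(t+1)-v(t)\bigr).
\end{equation}

\begin{thm}\label{thm:above}
If $k\ge\xi$ then $\Dv_k\asymp x^k$.
\end{thm}

\proof Only the upper bound needs proof, by the definition of $\preceq$. Let $W$ be a least mass filling of a cycle in $\Omega_r$ of mass at most $Ar^k$, so that $\M(W)\le CAr^k$. By \eqref{eq:growth}, $v(t+1)\ge(1+1/C)v(t)$ for $t<r$. For large $r$ this forces $v(t)=0$ for $t\le r/2$. Hence $W$ lies in $\Omega_{r/3}$. \endproof

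\section{Lower bounds below the rank}\label{sec:lower}

\begin{thm}\label{thm:lower}
The following hold for both versions of divergence.
\begin{enumerate}
\item If $k<\xi$ then $\Dv_k\succeq x^{k+2}$.
\item $\Dv_{\xi-1}\succeq e^x$.
\item If $\omega=\xi-1$ then $\Dv_{\xi-1}(r)=\infty$ for large $r$.
\end{enumerate}
\end{thm}

For spheres, (1) is \cite[Theorem 3.4]{BD}. We give a version of that argument for chains.

\proof Fix a centre $o$ and put $n=k+1$. In each case we use Lipschitz maps $\iota\colon\R^n\to X$ and $\Phi\colon X\to\R^n$, with $\iota$ cellular, $\iota(0)=o$, and $\Phi\iota$ at bounded distance from the identity. Let $F=\iota_*[-R,R]^n$, where $R$ is an integer close to a large fixed multiple of $r$. Then $\partial F$ is carried by a sphere in $\Omega_r$ of volume at most $A_0r^k$. Suppose that $D$ is a chain in $\Omega_{\delta r}$ with $\partial D=\partial F$. It suffices to bound $\M(D)$ from below.

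Let $\vartheta_a$ be the volume form of $\R^n$ restricted to $[-a,a]^n$. The integral of $\Phi^*\vartheta_a$ over any $n$--cycle is zero. By degree,
\begin{equation}\label{eq:degree}
\int_D\Phi^*\vartheta_a=\int_F\Phi^*\vartheta_a=(2a)^n\qquad\text{for }a\le r.
\end{equation}

(1) Choose a multicurve $\sigma$ with $k$ curves and exactly one non-annular piece, and a pseudo-Anosov $f$ supported in that piece. Let $\iota(\bt,m)=T^\bt f^mo$, with $\bt$ supported on $\sigma$. By \cite[Proposition 2.12]{BD}, there is a coarsely Lipschitz function $\phi$ with $\phi\iota(\bt,m)=m+O(1)$ that has bounded variation on $B(x,\dist(x,\iota(\R^n))/C)$ for every $x$.

Let $\epsilon>0$ be small compared with $\delta$. Give length $1/r$ to the edges outside the $\epsilon r$--neighborhood of $\iota(\R^n)$, and length $1$ to the others. In the resulting metric $d'$, we have $|\phi(x)-\phi(y)|\le Kd'(x,y)+K$, with $K=K(\epsilon)$. So $\psi(x)=\inf_y(\phi(y)+Kd'(x,y))$ is $K$--Lipschitz for $d'$, and within $K$ of $\phi$.

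There are numbers $b_\gamma$ with $\tau_\gamma(f^mo)=b_\gamma m+O(1)$. Let $\Phi$ have coordinates $\tau_\gamma-b_\gamma\phi$, for $\gamma\in\sigma$, and $\psi$, extended affinely over simplices. Consider a simplex of $D$ whose image meets $[-\epsilon r,\epsilon r]^n$. It is at distance more than $2\epsilon r$ from $\iota(\R^n)$, since otherwise it would be within $C\epsilon r+K<\delta r$ of $o$. On it the Jacobian of $\Phi$ is therefore at most $K/r$. By \eqref{eq:degree}, $\M(D)\ge(2\epsilon r)^nr/K$.

\medskip

(2) Now $n=\xi$. For a pants decomposition $P$, let $\iota(\bt)=T^\bt o$ and $\Phi=(\tau_\gamma)_{\gamma\in P}$. Let $W$ be any filling of the cycle $F-D$, and use the notation of \eqref{eq:slice}. For $t<\delta r$ we have $(\partial W)_t=F_t$ and $\M(F_t)\le Ct^\xi$.

There are $\epsilon,t_0$, depending only on $S$, such that $\Phi(F-F_t)$ misses $[-\epsilon t,\epsilon t]^\xi$ for $t\ge t_0$. Since $F_t-E_t$ is a cycle, \eqref{eq:degree} shows that $\Phi^*\vartheta_{\epsilon t}$ has integral $(2\epsilon t)^\xi$ over $E_t$. Hence
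\begin{equation}\label{eq:increment}
v(t+1)-v(t)\ge t^\xi/C\qquad\text{for }t_0\le t<\delta r.
\end{equation}
Take $W$ of least mass. By \eqref{eq:increment}, the first term on the right of \eqref{eq:growth} is at most a multiple of the second. So $v(t+1)\ge(1+1/C)v(t)$ in this range, and $v(t_0+1)\ge1$. Thus $\M(W)\ge e^{\delta r/C}$ for large $r$. By Theorem \ref{thm:linear}, $\M(W)\le C\M(D)+Cr^\xi$.

\medskip

(3) A torsion-free subgroup of finite index in $G$ has cohomological dimension $2\xi-1-\omega=\xi$ \cite{Har}. The module of $\xi$--cycles is therefore a projective summand of $C_\xi(X)$. So there is an equivariant homomorphism $\beta\colon C_\xi(X)\to C_{\xi+1}(X)$ such that $\partial\beta$ is the identity on cycles. It moves supports a bounded distance and multiplies mass by a bounded factor. For $W=\beta(F-D)$ we get $v(t)\le Ct^\xi$ when $1\le t<\delta r-C$. For large $r$ this contradicts \eqref{eq:increment}, so $D$ does not exist. \endproof

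\section{Polynomial divergence}\label{sec:poly}

\begin{thm}\label{thm:poly}
If $k<\omega$ then $\Dv_k\preceq x^{k+2}$, for both versions of divergence.
\end{thm}

The theorem will follow from Propositions \ref{prop:model} and \ref{prop:push}. The first approximates finite sets by boxes, and the second pushes boxes out of a ball.

\subsection{Twisting away from the centre}

Fix a centre $o$ and a radius $r$. A signed curve $\pm\gamma$ is \emph{allowed} at $x$ if $\pm\tau_\gamma(x)\ge-\eta r$. Here $\eta>0$ depends only on $S$ and is chosen in the next proof.

\begin{lem}\label{lem:twist}
There is $\delta=\delta(S)>0$ with the following property. Let $Y'$ be a simplicial or cube complex of dimension at most $2\xi$, and let $f\colon Y'\to X$ be cellular and $K$--Lipschitz on cells. Let $E\subset Y'\times\OO$ be the union of the cells $e\times e'$ such that each signed curve in the support of $e'$ is $K$--short and allowed at $f(y)$, for every vertex $y$ of $e$.

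Then $f$ extends from $Y'\times\{0\}$ to a map $\Psi\colon E\to X$ that is $K'$--Lipschitz on cells. If $r$ is large in terms of $K$, then $\Psi(y,\bt)\in\Omega_{\delta r}$ whenever $f(y)\in\Omega_{r/2}$ or $\|\bt\|\ge r$.
\end{lem}

\proof On vertices put $\Psi(y,\bt)=T^\bt f(y)$. Since $T^\bt$ is an isometry and the curves are short, adjacent vertices have images within $K'$ of each other. So $\Psi$ extends.

Let $x=f(y)$ and $x'=T^\bt x$. The signs are allowed, so (T2) gives $|\tau_\gamma(x')|\ge|t_\gamma|-\eta r-C$ on the support of $\bt$. By (T1), $\|\bt\|\le C(|x'|+\eta r+1)$. Together with (T4), this gives
\[
|x|+\|\bt\|\le C_1(|x'|+\eta r)+K',
\]
where $C_1$ depends only on $S$. Take $\eta=\delta=1/(8C_1)$. \endproof

\begin{lem}\label{lem:conn}
If $1\le n\le\omega$, then $\Omega_r^{(n-1)}\to\Omega_{\delta r}$ is null-homotopic for large $r$.
\end{lem}

\proof For a simplex $e$ of $X$, let $L_e\subset L$ be spanned by the $\pm\gamma$ with $\pm\tau_\gamma\ge0$ at some vertex of $e$. These complexes increase with $e$. By Lemma \ref{lem:signed} with $j=0$ and induction on skeleta, there is $\phi\colon X^{(n)}\to L$ with $\phi(e)\subset L_e$, using only curves that are $C$--short on $e$. For large $r$ they are allowed at all vertices of $e$.

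Apply Lemma \ref{lem:twist} to the inclusion of $X^{(n)}$. The homotopy $\Psi(y,\theta r\phi(y))$, $\theta\in[0,1]$, keeps $\Omega_r^{(n-1)}$ in $\Omega_{\delta r}$, and ends in a map $X^{(n)}\to\Omega_{\delta r}$. Finally, $\Omega_r^{(n-1)}\to X^{(n)}$ is null-homotopic. \endproof

\subsection{Cubical models}

Let $Y$ be a $CAT(0)$ cube complex in which each hyperplane $h$ has a positive integer \emph{length} $\ell_h$. We give the edges dual to $h$ this length, and let $\tilde Y$ be the subdivision into unit cubes. The \emph{carrier} of $h$ is the union $h\times[0,\ell_h]$ of the cubes dual to it.

\begin{defn}\label{def:model}
A \emph{$K$--model} is such a complex with at most $K$ cubes, together with a domain $W_h$ for each hyperplane and a cellular map $f\colon\tilde Y\to X$, such that:
\begin{enumerate}
\item crossing hyperplanes have disjoint domains;
\item for each $h$ there are $g_h(t)\in G$, $t=0,\dots,\ell_h$, supported in $W_h$, with $f(y,t)=g_h(t)f(y,0)$ for all vertices $(y,t)$ of $\tilde Y$ in the carrier of $h$;
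\item $f$ is $K$--Lipschitz on unit cubes, and $\partial W_h$ is $K$--short at the images of those vertices.
\end{enumerate}
\end{defn}

By (1), $\dim Y\le\xi$. Splitting a hyperplane into several parallel ones gives a model again.

\begin{prop}\label{prop:model}
For every $m$ there is $K$ such that every set $F$ of at most $m$ vertices of $X$ has a $K$--model, with a map $a\mapsto\hat a$ from $F$ to the vertices of $Y$, satisfying the following. First, $\dist(f(\hat a),a)\le K$. Second, let $\Delta\subset F$ have $j$ points and diameter at most $s$, and let $Y_\Delta$ be the convex hull of $\hat\Delta$. Then the lengths of the edges of $Y_\Delta$ and the diameter of $f(Y_\Delta)$ are at most $C_js+K$, where $C_j$ depends only on $S$ and $j$.
\end{prop}

It is important that $C_j$ does not depend on $m$.

\proof Take $\Pi$ and $\lambda$ as in (P4), and view $\Pi$ as the vertex set of a $CAT(0)$ cube complex. For $x\in\Pi$ we write $\pi_U(x)$ for $\pi_U(\lambda x)$. The sign $\approx$ and the word ``bounded'' refer to errors that depend only on $m$ and $S$.

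\step{Step 1.} Consider a square of $\Pi$ with opposite sides $xy$ and $x'y'$, and a domain $U$. Each corner projects near a geodesic between the projections of its two neighbours. Computing each diagonal in two ways gives
\[
d_U(x,y)\approx d_U(x',y'),\qquad d_U(x,x')\approx d_U(y,y'),
\]
and shows that both diagonals have length about $d_U(x,y)+d_U(x,x')$. By the four point condition, one of these two summands is bounded.

Suppose that $d_U(x,y)$ and $d_V(x,x')$ are both large. We claim that $U$ and $V$ are disjoint. They are distinct, and $d_U(x,x')$, $d_U(y,y')$, $d_V(x,y)$, $d_V(x',y')$ are bounded. If they overlap, some corner is far from $\partial V$ in $U$ and far from $\partial U$ in $V$, contrary to (P2). If $U\subsetneq V$, then (P2) applied to the sides $xy$ and $x'y'$ puts $\pi_V(\partial U)$ near both $\pi_V(x)$ and $\pi_V(x')$, which is impossible. The case $V\subsetneq U$ is symmetric.

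\step{Step 2.} For each hyperplane $h$ of $\Pi$ fix a dual edge $x_hy_h$. Let $\UU_h$ be the set of domains with $d_U(x_h,y_h)>M$, where $M=M(m)$ is large. Any two dual edges are joined by boundedly many squares. So along every dual edge, $d_U$ is large for $U\in\UU_h$ and bounded otherwise.

Group the members of $\UU_h$ by the equivalence relation generated by non-disjointness. Each class fills a domain, which we call a \emph{support} of $h$. Distinct supports of $h$ are disjoint. By Step 1, the supports of crossing hyperplanes are disjoint too.

Let $\sigma_h$ be the union of the boundaries of the supports of $h$. We claim that $\sigma_h$ has bounded length at both ends of each dual edge $xy$. Let $W$ be a support, and let $V$ be cut by $\partial W$. Then $V$ lies in no support of $h$, so $d_V(x,y)$ is bounded. Also, $V$ is not disjoint from $W$. Hence some $U\in\UU_h$ in $W$ overlaps $V$ or is properly nested in it. In both cases (P2) gives $d_V(x,\partial U)\le d_V(x,y)+C$. Since $\partial U$ and $\partial W$ are disjoint, $d_V(x,\partial W)$ is bounded. The claim follows from (P3).

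\step{Step 3.} The supports of $h$ are pieces of $\sigma_h$. By (P3), we may describe the ends of a dual edge $xy$, oriented like $x_hy_h$, by their coordinates in the pieces. In a piece that is not a support, the coordinates of $x$ and $y$ agree up to bounded error. In a support, the coordinates of $x$ and $y$ agree with those of $x_h$ and $y_h$ up to bounded error. This is because $x_h$ is joined to $x$, and $y_h$ to $y$, by edges dual to hyperplanes that cross $h$.

For each support $W$ choose $g_W$, supported in $W$, that takes the $W$--coordinate of $x_h$ near that of $y_h$. If $W$ is not an annulus, adjust $g_W$ by boundary twists so that it moves the coordinates in the boundary annuli a bounded amount. The product $g$ of the $g_W$ then satisfies $g\lambda x\approx\lambda y$ for every dual edge.

Fix a vertex $o_*$. Choose $u\in G$ with $uo_*\approx\lambda x_h$, such that $u^{-1}$ takes the supports of $h$ to one of finitely many standard configurations, depending only on $S$. By undistortedness, $u^{-1}gu$ is a word $s_1\cdots s_\ell$ in fixed generators of the groups of these standard domains, with
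\[
\ell\le C\dist(\lambda x_h,\lambda y_h)+K.
\]
We sort the word into one non-empty block for each support, using the identity as a letter if necessary. The elements $g(t)=us_1\cdots s_tu^{-1}$ satisfy
\begin{equation}\label{eq:path}
\dist\bigl(g(t)\lambda x_h,\,g(t')\lambda x_h\bigr)\le C|t-t'|+K.
\end{equation}

\step{Step 4.} Replace $h$ by one hyperplane for each block, with the support as domain and the length of the block as length. If $h$ has no support, collapse it; its dual edges have bounded images by (P1). This defines $Y$.

Label the successive unit edges across $h$ by $g(t)g(t-1)^{-1}$. In each unit square, opposite sides have equal labels and adjacent sides have commuting labels. As $\tilde Y$ is simply connected, there is a map $f$ on its vertices that agrees with $\lambda$ at one vertex of $\Pi$, and changes along each edge by the action of its label. By Step 3 and induction along edge paths, $f\approx\lambda$ on $\Pi$.

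Moving parallel to $h$ changes $f$ by an isometry that commutes with all $g(t)$ and fixes $\sigma_h$. So \eqref{eq:path} and Step 2 hold throughout the carrier of $h$, and the bound on $\ell$ holds for every dual edge. Extending $f$ over the unit cubes gives a model.

If $z$ lies in the median interval $[x,y]$ of $\Pi$, compare the medians of $(x,y,z)$ and $(x,x,z)$. This gives $\dist(\lambda x,\lambda z)\le C\dist(\lambda x,\lambda y)+K$. In a median algebra, the hull of a set with one point added is the union of the intervals from that point to the previous hull. So the hull of $j$ points of $F$ of diameter $s$ has $\lambda$--image of diameter at most $C_js+K$. The bound on $\ell$ and \eqref{eq:path} give the required estimates for $Y_\Delta$. \endproof

\subsection{Pushing a model out of the ball}

\begin{prop}\label{prop:push}
Let $n\le\omega$. Let $(Y,f)$ be a $K$--model with all $\ell_h\le Kr$, where $r$ is large in terms of $K$. There is a Lipschitz homotopy $\Phi\colon Y^{(n)}\times[0,1]\to X$ with $\Phi_0=f$ such that, for every cube $c$ of $Y^{(n)}$:
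\begin{enumerate}
\item $\Phi_1(c)\subset\Omega_{\delta r}$, and $\Phi_1|_c$ has volume at most $K'r^{\dim c+1}$;
\item $\Phi|_{c\times[0,1]}$ has volume at most $K'r^{\dim c+2}$, and lies in $\Omega_{\delta r}$ if $f(c)\subset\Omega_{r/2}$.
\end{enumerate}
\end{prop}

\proof Split each hyperplane into boundedly many, so that every $\tau_\gamma\circ f$ varies by at most $\eta r$ on each cube. Say that a signed curve is \emph{allowed on $c$} if it is allowed at the images of all vertices of $\tilde Y$ in $c$. Then every curve has at least one sign allowed on $c$. Call $h$ \emph{wide} if $W_h$ has complexity at least $2$. Fix a linear order on the hyperplanes.

\step{Step 1.} For each wide $h$ we construct a $K'$--Lipschitz edge path $\nu_h\colon[0,\ell_h]\to L$, taking integers to vertices and using only curves of $\CC(W_h)$. The curves of $\nu_h[t,t+1]$ will be $K'$--short and allowed at the images of all vertices of the carrier with $h$--coordinate $t$ or $t+1$.

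Let $x_0,\dots,x_{\ell_h}$ be the images of the vertices along one dual edge. Choose $\gamma_t\in\CC(W_h)$ short at $x_t$. The complex $\CC(W_h)$ is connected, and there are finitely many local configurations up to $G$. So $\gamma_t$ is joined to $\gamma_{t+1}$ by a path of bounded positive length through short curves. Give each curve $\gamma$ on it, except the last, the sign of $\tau_\gamma(x_t)$. Give $\gamma_{\ell_h}$ the sign of its twisting at $x_{\ell_h}$.

Any other vertex with $h$--coordinate $t$ has image $bx_t$, where $b$ is a product of classes supported in domains disjoint from $W_h$. Such a $b$ fixes every curve of $\CC(W_h)$. Our curves therefore remain short at $bx_t$. Each is crossed by a short curve of $\CC(W_h)$, so by (T3) its twisting changes by a bounded amount. For large $r$ the signs remain allowed.

\step{Step 2.} For a cube $c$, let $L_c^0\subset L$ be spanned by the signed curves that are allowed on $c$ and cut no $W_h$ with $h$ dual to $c$. Such a curve has the same length at the images of all vertices of $\tilde Y$ in $c$.

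If no wide hyperplane is dual to $c$, put $L_c=L_c^0$. By Lemma \ref{lem:signed}, it is $(\omega-\dim c-1)$--connected. Otherwise let $h(c)$ be the first wide hyperplane dual to $c$, and let $L_c=v_c*L_c^0$ be the cone with a new vertex $v_c$.

Define $\ev_c\colon c\times L_c\to L$ to be the inclusion on $L_c^0$, to send $(y,v_c)$ to the value of $\nu_{h(c)}$ at the $h(c)$--coordinate of $y$, and to be affine along the cone lines. This makes sense because the curves of $\nu_{h(c)}$ are disjoint and distinct from those of $L_c^0$.

For a face $c$ of $d$ there is a simplicial map $L_d\to L_c$ that extends the inclusion $L_d^0\subset L_c^0$. If $h(d)$ is dual to $c$, then $h(d)=h(c)$ and we send $v_d$ to $v_c$. If not, $c$ lies at one end of the carrier of $h(d)$, and we send $v_d$ to the corresponding endpoint of $\nu_{h(d)}$. That endpoint is a vertex of $L_c^0$, by Step 1 and Definition \ref{def:model}(1). These maps compose correctly and are compatible with the maps $\ev$. The order on hyperplanes is what makes one cone vertex suffice.

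\step{Step 3.} The cubical barycentric subdivision of $Y^{(n)}$ has a cube $Q(c,d)$ of dimension $\dim d-\dim c$ for each pair $c\subseteq d$. The dual block $c^*=\bigcup_dQ(c,d)$ is the cone over $\bigcup_{d\supsetneq c}d^*$, which has dimension at most $n-\dim c-1$.

By downward induction on $\dim c$, we define maps $\phi_c\colon c^*\to L_c$ whose restriction to $d^*$ is the composition of $\phi_d$ with $L_d\to L_c$. The extension to $c^*$ exists because $L_c$ is a cone or is $(\omega-\dim c-1)$--connected, and $n\le\omega$. By the second part of Lemma \ref{lem:signed}, we may take $\phi_c$ simplicial on a subdivision with at most $K'$ simplices, using only $v_c$ and curves that are $K'$--short on $c$.

\step{Step 4.} Trisecting every edge cuts $Y^{(n)}$ into cells $c\times Q(c,d)$. Projection to the first factors is a map $\kappa$ that takes each cube of $Y^{(n)}$ to itself. The straight line homotopy from $f$ to $f\kappa$ has zero volume, and we begin with it.

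Apply Lemma \ref{lem:twist} to $f\colon\tilde Y\to X$. On $c\times Q(c,d)\times[0,1]$ consider
\[
(y,u,\theta)\longmapsto\bigl(y,\ \theta r\,\ev_c(y,\phi_c(u))\bigr).
\]
These maps agree on overlaps and take values in $E$. Their composition with $\Psi$ starts at $f\kappa$, and is the second half of $\Phi$. The inclusions in (1) and (2) follow from Lemma \ref{lem:twist}.

It remains to bound the volume. Regard $Q(c,d)$ as a unit cube. The partial derivatives of the displayed map are at most $K'r$ in the directions of $Q(c,d)$, in the direction of $\theta$, and in the direction dual to $h(c)$ if there is one. They equal $1$ in all other directions of $c$. The edges of $c$ have length at most $Kr$. So at $\theta=1$ the cell has volume at most
\[
K'\,r^{\dim c}\cdot r\cdot r^{\dim d-\dim c}=K'r^{\dim d+1},
\]
and the variable $\theta$ contributes one more factor $r$. Each cube $d$ consists of boundedly many such cells. \endproof

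\subsection{Proof of Theorem \ref{thm:poly}}

Let $Z$ be a $k$--cycle in $\Omega_r$ with $\M(Z)\le Ar^k$. Put $s=\epsilon r$, where $\epsilon$ is small and depends only on $S$ and $k$. Below, $K$ depends also on $A$ and $\epsilon$.

By Lemma \ref{lem:approx} and Markov's inequality, we can choose $\rho$ so that $\zeta=\rho_*Z$ has mass at most $K$ and $\M(HZ)\le Kr^{k+1}$. We have $Z=\str\,\zeta+\partial HZ$. The components of the support of $\zeta$ can be treated separately, so assume it is connected. Its base points then form a set $F$ of at most $K$ points and diameter at most $Kr$. Take the model of Proposition \ref{prop:model}, and replace $Y$ by $Y_F$, so that all $\ell_h\le Kr$.

For a simplex $\Delta$ in the support of $\zeta$, let $Y_\Delta$ be the hull determined by its base points. These hulls are contractible and increase with $\Delta$. So there is a chain map $\alpha$ from the support of $\zeta$ to $C_*(Y)$, with $\alpha\Delta$ in $Y_\Delta$. Since $Y$ has at most $K$ cubes, its coefficients can be bounded by $K$. Define inductively
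\[
H'\Delta=c_y\bigl(\str\,\Delta-f_*\alpha\Delta-H'\partial\Delta\bigr),
\]
where $y$ is a base point of $\Delta$. Then $\str\,\zeta=f_*\alpha\zeta+\partial H'\zeta$ and $\M(H'\zeta)\le Kr^{k+1}$.

The chains $HZ$ and $H'\zeta$, and all the sets $f(Y_\Delta)$, lie within $Cs+K$ of $Z$. Choose $\epsilon$ with $C\epsilon<1/4$. For large $r$ they then lie in $\Omega_{r/2}$.

Write $\alpha\zeta=\partial D$, where $D$ is a sum of at most $K$ cubes of $Y$. Apply Proposition \ref{prop:push} with $n=k+1\le\omega$. The chain
\[
HZ+H'\zeta\pm\Phi_*(\alpha\zeta\times[0,1])+(\Phi_1)_*D
\]
fills $Z$ in $\Omega_{\delta r}$, and has volume at most $K'r^{k+2}$. This proves the theorem for cycles.

For spheres of dimension $k\ge2$, apply Lemmas \ref{lem:hur} and \ref{lem:conn} with $\Omega=\Omega_{\delta r}$ and $\Omega'=\Omega_{\delta^2r}$.

Finally, consider a loop in $\Omega_r$ of length at most $Ar$. Cut it into at most $K$ arcs of length at most $s$, and let $F$ be the set of their endpoints. For consecutive endpoints $a,b$, join $\hat a$ to $\hat b$ by a geodesic edge path in $Y_{\{a,b\}}$. The homotopies $q_a$ give an annulus in $\Omega_{r/2}$, of area at most $Kr^2$, from the given loop to the $f$--image of the resulting loop in $Y$. That loop has at most $K$ edges, so it bounds a disc in $Y$ with at most $K'$ squares. Apply $\Phi$ to the loop in $Y$ and $\Phi_1$ to the disc. The result is a disc in $\Omega_{\delta r}$ of area at most $K'r^3$. \qed

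\section{Exponential divergence}\label{sec:exp}

\begin{thm}\label{thm:exp}
If $\omega<\xi-1$ and $k\le\xi-1$, then $\Dv_k\preceq e^x$, for both versions of divergence.
\end{thm}

The hypothesis $\omega<\xi-1$ means that $g\ge2$ and $S$ is not the closed surface of genus $2$. We will contract the compactly supported cochain complex of $X$ in degrees at most $\xi$, with estimates.

Fix a centre $o$. The \emph{weight} $|e|$ of a simplex of $X$ is its distance from $o$. The weight of a multicurve is $|\sigma|=\dist(o,X_\sigma)$, so $|\sigma'|\le|\sigma|$ if $\sigma'\subset\sigma$. At most $e^{Ct+C}$ simplices and multicurves have weight at most $t$.

A homomorphism between free abelian groups with weighted bases is \emph{tame} if it takes each basis element $b$ to a chain of mass at most $e^{C|b|+C}$, made of elements of weight at most $C|b|+C$. The constant must not depend on $o$. Sums and compositions of tame maps are tame.

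\subsection{Duality}

\begin{lem}\label{lem:dual}
The complexes $C_c^{2\xi-*}(X)$ and $\widetilde C_{*-1}(\CC(S))$ are chain homotopy equivalent, by tame maps and tame homotopies.
\end{lem}

\proof Let $\Gamma<G$ be torsion-free of finite index. Poincar\'e--Lefschetz duality gives a quasi-isomorphism $C_c^{2\xi-*}(X)\to C_*(X,\partial X)$ of finitely generated free $\mathbb{Z}\Gamma$--complexes. It is thus an equivariant homotopy equivalence, and equivariant maps between such complexes are tame.

Form the double complex $\mathcal D=\bigoplus_\sigma C_*(X_\sigma)$, over all multicurves including the empty one. Its second differential deletes curves. A basis element $(\sigma,e)$ has weight $|e|$ and degree $\#\sigma+\dim e$. There are natural tame chain maps from $\mathcal D$ to $C_*(X,\partial X)$ and to $\widetilde C_{*-1}(\CC(S))$. We show that both mapping cones are tamely contractible.

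For the first map, fix $e$. The $\sigma$ with $e\subset X_\sigma$ are the subsets of one multicurve, which is empty exactly when $e\not\subset\partial X$. So the rows of the cone have contractions that preserve weights and do not increase mass.

For the second map, fix $\sigma$, and let $o_\sigma$ be a vertex of $X_\sigma$ nearest to $o$. By (P3) and the contractibility of $X_\sigma$, there is a cellular $C$--Lipschitz retraction $X\to X_\sigma$. Composing it with $c_{o_\sigma}$ contracts the augmented complex of $X_\sigma$. This is tame, since $\dist(o_\sigma,e)\le2|e|$ for $e\subset X_\sigma$.

In either case let $c$ be the contraction of the rows or columns, and $d$ the total differential. Then $dc+cd=\id+N$, where $N$ is tame, nilpotent, and commutes with $d$. So $c(\id+N)^{-1}$ is a tame contraction of the cone. \endproof

\subsection{The top dimension of the curve complex}

\begin{lem}\label{lem:top}
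If $\omega<\xi-1$, then $\partial\colon C_{\xi-1}(\CC(S))\to C_{\xi-2}(\CC(S))$ has a tame left inverse.
\end{lem}

\proof For each pants decomposition $P$ we find integers $m(P,\sigma)$ such that every chain $c\in C_{\xi-1}(\CC(S))$ satisfies
\[
c(P)=\sum_\sigma m(P,\sigma)\,\partial c(\sigma).
\]
We require that $|m(P,\sigma)|\le e^{C|\sigma|+C}$, and that $m(P,\sigma)=0$ unless $|P|\le C|\sigma|+C$. We use induction on $\xi$.

\medskip
\noindent\emph{Case 1.} Suppose some $\gamma\in P$ has a single non-annular piece $S'$, and that $S'$ has genus at least $2$. This covers every $P$ if $g\ge3$, since $P$ contains a non-separating curve. It also covers every $P$ with a curve that bounds a twice punctured disc.

The link of $\gamma$ is $\CC(S')$, and restriction to the simplices containing $\gamma$ commutes with $\partial$ up to sign. Apply the inductive hypothesis to $S'$, with centre the projection of $o_\gamma$, and denote the weights there by $|\cdot|'$. For $\sigma\ni\gamma$, the product structure (P3) gives
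\[
|\sigma|\le|\gamma|+C|\sigma\setminus\gamma|'+C,\qquad |\gamma|+|\sigma\setminus\gamma|'\le C|\sigma|+C.
\]
So the coefficients for $P\setminus\gamma$ have the required properties.

\medskip
\noindent\emph{Case 2.} Otherwise $g=2$, and a chosen puncture $*$ lies in a pair of pants bounded by two curves of $P$. Filling in $*$ gives a surface $\bar S$ and a pants decomposition $\bar P$. Fix a hyperbolic metric on $\bar S$, and let $T$ be the tree dual to the geodesic lifts of $\bar P$ in $\mathbb H^2$.

By \cite[\S7]{KLS}, the simplices of $\CC(S)$ that map onto $\bar P$ correspond equivariantly to the vertices and edges of $T$. A vertex $v$ gives a multicurve $\sigma_v$ with $\xi-1$ curves. An edge $e=vw$ gives the pants decomposition $P_e=\sigma_v\cup\sigma_w$. Thus $P=P_e$ for some $e$. Any other pants decomposition containing $\sigma_v$ has a curve enclosing $*$ and a second puncture, and so falls under Case 1.

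We claim that if $e$ separates $v$ from $w$, then
\begin{equation}\label{eq:wall}
|P_e|\le C\max\{|\sigma_v|,|\sigma_w|\}+C.
\end{equation}
Assume this. Let $v_0$ minimize $|\sigma_v|$, and let $V$ be the set of vertices that $e$ separates from $v_0$. Then $|P|\le C|\sigma_v|+C$ for all $v\in V$. Orient every $\sigma_v$ by one fixed ordering of $\bar P$. The two ends of an edge occur with opposite signs in the boundary of its pants decomposition, so
\[
\sum_{v\in V}\partial c(\sigma_v)=\pm c(P)+\sum_{P'}\pm c(P').
\]
Here each $P'$ falls under Case 1 and contains some $\sigma_v$ with $v\in V$. In particular $|P|\le C|P'|+C$. Substitute the formulas for the $c(P')$. For a given $\sigma$, at most $e^{C|\sigma|+C}$ of them have $m(P',\sigma)\ne0$, so the resulting coefficients satisfy our requirements.

\medskip
It remains to prove \eqref{eq:wall}. Let $z\in\mathbb H^2$ be a lift of $*$. Each element of $G$ has a bi-Lipschitz lift fixing $z$, and so acts on the circle at infinity and on geodesics. The point-pushing subgroup $\pi=\pi_1(\bar S)$ acts there as the deck group. Let $l$ be the geodesic dual to $e$. Say that $u\in G$ is \emph{near} $l$ if $\dist(z,u^{-1}l)\le C_0$, for a large constant $C_0=C_0(S)$.

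Write $|u|=|uo_*|$ for a fixed vertex $o_*$, and let $t$ be the maximum in \eqref{eq:wall}. Choose $u_v,u_w$ with $|u_v|,|u_w|\le t+C$, such that $u_v^{-1}\sigma_v$ and $u_w^{-1}\sigma_w$ lie in a fixed finite set. Then $z$ is at bounded distance from the region $u_v^{-1}v$. So either $u_v$ is near $l$, or $z$ lies on the $v$--side of $u_v^{-1}l$. The same holds for $w$. By the Morse lemma, if multiplying $u$ by a generator changes the side of $u^{-1}l$ on which $z$ lies, then $u$ is near $l$. Hence a word geodesic from $u_v$ to $u_w$ contains an element $u$ near $l$.

If $u$ is near $l$ and $s$ is a generator, then $(us)^{-1}l$ is at bounded distance from $z$. It covers a simple closed geodesic, and all of these lie in a fixed compact subset of $\bar S$. So $us\alpha$ is near $l$ for some $\alpha$ in a fixed finite subset of $\pi$. Follow the word geodesic from $u$ back to $u_v$, inserting such a correction after each letter. Since $\pi$ is normal, we reach an element $u'\in u_v\pi$ that is near $l$, with $|u'|\le Ct+C$.

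Now $u'^{-1}\bar P=u_v^{-1}\bar P$ lies in a fixed finite set, and $u'^{-1}l$ is one of the finitely many lifts of its curves within $C_0$ of $z$. Hence $u'^{-1}P_e$ lies in a fixed finite set, and $|P_e|\le|u'|+C$. \endproof

\subsection{Proof of Theorem \ref{thm:exp}}

Let $n=k+1\le\xi$. By Lemma \ref{lem:dual}, degree $n$ of $C_c^*(X)$ corresponds to degree $2\xi-n-1$ of the curve complex, which has dimension $\xi-1$. If $n<\xi$, that chain group is zero. If $n=\xi$, Lemma \ref{lem:top} applies. In both cases, writing $d$ for the coboundary, we obtain tame maps $\beta,\beta'$ with
\[
\id=d\beta+\beta'd\qquad\text{on }C_c^n(X).
\]

Let $Z$ be any $k$--cycle in $\Omega_r$, and let $D$ be a least mass filling. For a simplex $e$, let $e^*$ be the dual cochain. Let $W$ be the $(n+1)$--chain with coefficient $\langle\beta'e^*,D\rangle$ on each simplex $e$ with $|e|\le r$, and zero elsewhere. By tameness, $\M(W)\le e^{Cr}\M(D)$. For an $n$--simplex $e$ with $|e|\le r$,
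\[
\langle e^*,\partial W\rangle=\langle\beta'de^*,D\rangle=\langle e^*,D\rangle-\langle\beta e^*,Z\rangle.
\]
The last term vanishes when $C|e|+C<r$. So $D-\partial W$ fills $Z$ in $\Omega_{\delta r}$, for some $\delta=\delta(S)$ and all large $r$. Its mass is at most $e^{Cr}\Fill(Z)$. With \eqref{eq:eucl}, this proves the theorem for cycles.

For spheres, note that $\omega\ge2$, so the case $k=1$ follows from Theorem \ref{thm:poly}. For $2\le k\le\xi-1$, by Lemma \ref{lem:hur} it suffices to find $\delta_k>0$ such that $\Omega_r^{(k-1)}\to\Omega_{\delta_kr}$ is null-homotopic for large $r$. For $k=2$ this is Lemma \ref{lem:conn}. Suppose it holds for some $k<\xi-1$. We placed no bound on $\M(Z)$ above, so Lemma \ref{lem:hur} shows that every $k$--sphere in $\Omega_{\delta_kr}$ is null-homotopic in $\Omega_{\delta\delta_k^2r}$. The null-homotopy of $\Omega_r^{(k-1)}$ therefore extends over the $k$--simplices, and we may take $\delta_{k+1}=\delta\delta_k^2$. \qed

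\end{document}
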